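\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Integrability in periodic foldable tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study tiling billiards in periodic tilings of the plane that can be folded flat. For every combinatorial type, we prove that in almost every such tiling each ray of light is periodic or travels along a strip. This was known for tilings by one triangle or one cyclic quadrilateral. The proof settles a case of Novikov's problem, in arbitrary genus, in which a symmetry exchanges the two sides of the surface.
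\end{abstract}

\section{Introduction}

Color the tiles of a planar tiling black and white so that neighbors have different colors, and give the two colors opposite indices of refraction. A ray of light that crosses an edge then continues along its mirror image in that edge. This system is called a \emph{tiling billiard}. We ignore trajectories that hit a vertex.

All our tilings are edge-to-edge tilings by strictly convex polygons. Each is invariant, with its coloring, under a lattice which we identify with $\Z^2$, and $V$ denotes the number of orbits of vertices. A tiling is \emph{foldable} if the black angles at every vertex add up to $\pi$. It is \emph{integrable} if each trajectory is contained in a strip of finite width. In a foldable tiling a non-periodic trajectory never returns to a tile. So if the tiling is integrable, every trajectory is periodic or spreads along its strip at a linear rate.

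\begin{theorem}\label{thm:main}
For every combinatorial type, almost every periodic foldable tiling is integrable.
\end{theorem}

The foldable tilings of one type, up to similarity, form a semialgebraic set, and ``almost every'' refers to Lebesgue measure on its smooth part. We study this set in \S\ref{sect:space}, where Theorem \ref{thm:main} is deduced from Theorem \ref{thm:bloch} below.

\begin{example}
The tilings generated by half-turns from a triangle ($V=1$) or from a cyclic quadrilateral ($V=2$) are foldable. For triangles there are non-integrable tilings, parametrized by the Rauzy gasket \cite{BDFI,HP}, so the word ``almost'' cannot be dropped.
\end{example}

A \emph{Bloch map} on a periodic tiling, not necessarily colored, is a continuous map $O:\R^2\to\C$ that is affine on each tile, is non-zero at the vertices, and satisfies
\[
O(z+n)=e^{\pi i\,\alpha\cdot n}\,O(z)\qquad(n\in\Z^2)
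\]
for some $\alpha\in\R^2$. Choose a representative $v$ of each orbit of vertices and write $O(v)=r_ve^{\pi i a_v}$ with $r_v>0$. We call $(\alpha,a)\in\R^{V+2}$ a \emph{phase vector} of $O$. A \emph{level line} is a connected component, containing no vertex, of a level set of one of the functions
\[
g_\theta=\Im\big(e^{-\pi i\theta}O\big),\qquad\theta\in\R .
\]

\begin{theorem}[Level lines]\label{thm:bloch}
For every combinatorial type there is a Lebesgue null set $\mathcal N\subset\R^{V+2}$ with the following property. If a Bloch map has a phase vector outside $\mathcal N$, then there are a direction and a constant $B$ such that every level line lies in a strip of width $B$ in that direction.
\end{theorem}

On a triangulation the values $O(v)$ are arbitrary, so the theorem applies to almost every piecewise linear Bloch wave.

The proof has parallels with the work of Davis and Hooper on the trihexagonal tiling \cite{DH}. They fold trajectories onto lines and replace the billiard by a periodic cover of a compact system. They sort the lattice directions into periodic and drift-periodic ones by a congruence. They then reach almost every direction through the criterion of Hubert and Weiss \cite{HW}, which uses cylinders that are wide enough to survive a change of direction.

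Like them we fold trajectories, and we then work with the lattice of rational phase vectors. A congruence forces closed trajectories, and wide cylinders carry them to nearby parameters. The trihexagonal tiling is not foldable in our sense, and there the outcome is ergodicity. Here it is integrability.

In \cite{DH} the cylinders are controlled by a lattice Veech group, which we do not have. We use planarity instead. It shows that the set of parameters where a wide cylinder survives is thick relative to the lattice (\S\ref{sect:persist}). This set is also convex, so counting lattice points bounds its volume from below, however distorted its shape may be (\S\ref{sect:count}).

\subsection{Context and questions}

\subsubsection{Tiling billiards}
The subject was named in \cite{DDRS}. Triangle tilings were analyzed by Baird-Smith, Davis, Fromm and Iyer \cite{BDFI} and by Hubert and Paris-Romaskevich \cite{HP}. Typical integrability for cyclic quadrilaterals is due to Dynnikov, Hubert, Mercat, Paris-Romaskevich and Skripchenko; see the account in \cite{OP}. Paris-Romaskevich \cite{PR} proposed the study of general periodic foldable tilings through Novikov's problem in higher genus. To our knowledge, those two families are the only types for which Theorem \ref{thm:main} was known. Foldable tilings also appear in the dimer model, through the work of Kenyon, Lam, Ramassamy and Russkikh \cite{KLRR}, whose construction we use in \S\ref{sect:space}.

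\subsubsection{Novikov's problem}
The function $(z,\theta)\mapsto g_\theta(z)$ is triply periodic, and our level lines are plane sections of its level surfaces. This is Dynnikov's helicoid construction \cite{PR}. Novikov's problem asks how such sections behave; see \cite{DeLeo}. The idea of starting from rational planes and perturbing goes back to Zorich \cite{Z} and Dynnikov \cite{Dy}.

Dynnikov proved that, for a given direction of planes, chaotic sections occur on at most one level. This makes them rare on a generic surface. It says nothing about our zero level, which the symmetry $g_{\theta+1}=-g_\theta$ makes the critical one for all parameters. For the Rauzy gasket, Avila, Hubert and Skripchenko \cite{AHS} proved a bound on Hausdorff dimension. Our method gives no such bound.

\begin{question}
Do the non-integrable tilings of each type have less than full Hausdorff dimension?
\end{question}

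\subsection{Outline of paper}
\begin{itemize}
\item In \S\ref{sect:defs}, we fold the tiling and encode the zero level by signs on vertices.
\item In \S\ref{sect:iet}, we pass to an interval exchange and reduce Theorem \ref{thm:bloch} to the existence of closed leaves.
\item In \S\ref{sect:lattice}, we find closed leaves at lattice points.
\item In \S\ref{sect:persist}, we show that wide cylinders persist.
\item In \S\ref{sect:count}, we count lattice points and finish the proof of Theorem \ref{thm:bloch}.
\item In \S\ref{sect:space}, we show that phases are generically coordinates on the space of tilings, and prove Theorem \ref{thm:main}.
\end{itemize}

\section{Definitions and basic observations}\label{sect:defs}

\subsection{The folding map}\label{sect:fold}
In a foldable tiling, the reflections in the edges around a vertex compose to the identity. Hence there is a continuous \emph{folding map} $O:\R^2\to\C$ which is an isometry on each tile, preserves orientation on black tiles and reverses it on white ones. It sends each trajectory into a line. So each trajectory is a component of a level set of some $g_\theta$.

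We have $O(z+n)=R_nO(z)$ for commuting orientation-preserving isometries $R_n$. Suppose these are all translations. Then $g_\theta$ is the sum of a linear and a periodic function. If the linear part is non-zero, its level sets lie in strips. If it is zero, the trajectories are periodic or drift-periodic (invariant under a non-zero translation). Such a tiling is therefore integrable.

Otherwise we call the tiling \emph{rotational}. The $R_n$ then have a common fixed point, which we place at $0$. If no vertex folds to $0$, then $O$ is a Bloch map with $\alpha\notin2\Z^2$.

\subsection{Sites and signs}
Fix a combinatorial type, and one tiling of this type in which to draw pictures. Put $d=V+3$. We use homogeneous parameters $y=(N,p,A)\in\R\times\R^2\times\R^V$. If $N>0$, we say $y$ \emph{lies over} the phase vector $(p/N,A/N)$. A phase vector $x=(\alpha,a)$ is identified with $(1,\alpha,a)$.

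A \emph{site} is a pair $s=(v+n,k)$ consisting of a vertex and an integer. Its \emph{height} is the linear function of $y$ given by
\[
h_y(s)=A_v+p\cdot n+kN .
\]
The group $\Z^3$ acts on sites, and $c=(n,k)$ raises heights by $y\cdot c:=p\cdot n+kN$.

A height $t$ is \emph{regular} if no site has height $t$. Over each vertex $z$ there are then a \emph{lower site} $(z,k-1)$ and an \emph{upper site} $(z,k)$ whose heights enclose $t$. We give $z$ the \emph{sign} $(-1)^k$. For a Bloch map and $N=1$, this is the sign of $g_t(z)$. An edge is \emph{mixed} if its endpoints have opposite signs. The subgroup $\Gamma=\Z^2\times2\Z$ preserves signs, and all of $\Z^3$ preserves mixed edges.

A phase vector is \emph{admissible} if, for every tile, the sites over its vertices have distinct heights and at most two of its edges are mixed at any regular height. The second condition holds for every Bloch map, by convexity. The first fails only on countably many hyperplanes. Near an admissible vector, the order of the sites over each tile is constant. We work in a small ball $U'$ of admissible vectors on which this order is constant.

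\section{From the tiling to an interval exchange}\label{sect:iet}

\subsection{Gates, leaves and words}
At a regular height, the mixed edges form disjoint simple curves in the dual graph. We orient them with positive vertices on the left. A \emph{leaf} is such a curve together with its height. For a Bloch map, the leaves at height $t$ record the components of $\{g_t=0\}$.

A \emph{gate} $\gamma$ is a mixed edge together with the upper and lower sites of its two endpoints. These data remain valid on an open interval of heights $I_\gamma(y)$. The set of gates is the same for all $y$ over $U'$, and it has a finite number $Q$ of $\Gamma$-orbits. Following a leaf from one gate to the next, modulo $\Gamma$, defines an interval exchange on the disjoint union of $Q$ intervals.

A \emph{word} $W=(\gamma_0,\dots,\gamma_m)$ is a sequence of gates in which each can follow the previous one along a leaf. Its \emph{width} $w_W(y)$ is the height of its lowest upper site minus the height of its highest lower site. If a regular height $t$ lies between these two heights, the leaf through $\gamma_0$ at height $t$ follows $W$. Note that
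\begin{equation}\label{eq:concave}
w_W\text{ is a concave, positively homogeneous function of }y .
\end{equation}

A \emph{cycle} with \emph{displacement} $c\in\Gamma$ is a word with $\gamma_m=\gamma_0+c$ that is not a repetition, modulo $\Gamma$, of a shorter such word. It is \emph{closed} if $c=0$. We identify cycles that differ by a translation in $\Gamma$ or by the choice of starting gate, and we fix one representative of each.

\begin{lemma}[Few cycles are wide]\label{lem:few}
For $y$ over $U'$ and $\epsilon>0$, at most $Q$ cycles satisfy $|y\cdot c|\le\epsilon$ and $w_W(y)\ge6\epsilon$. In particular, at most $Q$ cycles satisfy $y\cdot c=0$ and $w_W(y)>0$.
\end{lemma}

\begin{proof}
Given such a cycle, choose a gate $\gamma$ containing its lowest upper site, of height $b$, and restart the cycle at $\gamma$. Some gates get translated by $c$, which moves their intervals by at most $\epsilon$. So every leaf through $\gamma$ with height in $(b-5\epsilon,b-\epsilon)$ follows the restarted cycle.

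Suppose two cycles $W,W'$ give the same $\gamma$ modulo $\Gamma$. The number $b$ is the top of $I_\gamma$, so it is the same for both. Take a leaf through $\gamma$ at height close to $b-3\epsilon$. After following either cycle it is back at $\gamma$ modulo $\Gamma$, still in the interval above. So its sequence of steps modulo $\Gamma$ begins both with $WW'$ and with $W'W$. Commuting words are powers of a common word \cite[Prop.~1.3.2]{Lo}, hence $W=W'$. For the last sentence let $\epsilon\to0$.
\end{proof}

\subsection{Spanning transversals}
\begin{definition}
A \emph{transversal} $\tau$ consists of a ball $U$ with closure in $U'$, a gate $\gamma_*$, and numbers $t_1<t_2$ such that $(Nt_1,Nt_2)\subset I_{\gamma_*}(y)$ for all $y$ over $U$. A leaf \emph{meets} $\tau$ if it crosses $\gamma_*$ at a height in this interval. The transversal is \emph{spanning} if there are linearly independent $c_1,c_2,c_3\in\Gamma$ such that, for every $y$ over $U$ and every $i$, some leaf meets both $\tau$ and its translate $\tau+c_i$.
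\end{definition}

\begin{theorem}[Closed leaves]\label{thm:closed}
If $\tau$ is spanning, then for almost every $x\in U$ some closed leaf meets $\tau$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:bloch} assuming Theorem \ref{thm:closed}]
Let $\mathcal N$ be the union of the exceptional sets of the countably many spanning transversals with rational data, together with all hyperplanes on which two distinct sites have equal height. Take a Bloch map with phase vector $x\notin\mathcal N$. Then $x$ is admissible, and $x\cdot c\ne0$ for all $c\in\Z^3\smallsetminus\{0\}$. By Lemma \ref{lem:few}, the closed leaves have bounded diameter and occupy finitely many intervals in the domain of the interval exchange.

First we show that not all leaves are closed. Otherwise, at each regular height $t$, the part of the plane enclosed by no leaf is connected, and its vertices have a common sign $e(t)$. This sign can be read off from any ball of a fixed large radius. We have $e(t+\alpha\cdot n)=e(t)$ and $e(t+1)=-e(t)$. Taking $\alpha\cdot n$ close to $1$ gives a contradiction.

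So there is a rational transversal $\tau$, with $U$ a small ball containing $x$, that meets no closed leaf at $x$. The first return map to $\tau$ is again an exchange of finitely many intervals. Thus a leaf meeting $\tau$ meets translates of $\tau$ with bounded gaps, and successive translates differ by elements of a finite set $D\subset\Gamma$. Each of these returns persists near $x$. If $D$ spanned $\R^3$, shrinking $U$ would make $\tau$ spanning, and $x$ would lie in $\mathcal N$. Hence $D$ lies in a rational plane $\Pi$.

The translates $\tau+c$ met by one leaf have $c$ in a coset of $\Pi$ and $x\cdot c$ in an interval of bounded length. So these $c$ lie within bounded distance of a line parallel to $\Pi\cap\{c:x\cdot c=0\}$. Projecting to the plane, we see that all leaves meeting translates of $\tau$ lie in strips of one direction and one width.

By Birkhoff's theorem, almost every such leaf has a mean velocity along its strip, which is the same in forward and backward time. It is non-zero, since the leaf never revisits a tile and a piece of strip of length $R$ meets $O(R)$ tiles. So for almost every height $t$, all leaves at height $t$ meeting translates of $\tau$ run from one end of their strip to the other. Call them walls.

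Since $\alpha$ is irrational, the translates of $\tau$ whose intervals contain $t$ are relatively dense in the plane, uniformly in $t$. A level line of $g_t$ cannot cross a component of $\{g_t=0\}$. It is therefore a wall or is trapped between two walls, and lies in a strip of a uniform width $B$. Finally, for arbitrary $\theta$, any compact piece of a level line of $g_\theta$ is a limit of pieces of level lines for such heights $t$.
\end{proof}

Until the end of \S\ref{sect:count} we fix a spanning transversal $\tau$. The letter $C$ denotes constants depending only on the type, on $U'$ and on $\tau$.

\section{Periodic and drift-periodic leaves}\label{sect:lattice}

Number the orbits of vertices $v_1,\dots,v_V$. A \emph{lattice point} is a parameter $y=(N,p,A)$ over $U$ with
\[
N\text{ an odd integer},\quad p\in2\Z^2,\quad\gcd(N,p_1,p_2)=1,\quad A_{v_i}\in\Z+i/V .
\]
Any two lattice points differ by an element of $\Z^d$. Fix one, and put $\Lambda=\{n\in\Z^2:p\cdot n\equiv0\bmod N\}$, a subgroup of index $N$. Each $n\in\Lambda$ has a unique lift $c=(n,k)$ with $y\cdot c=0$, and our congruences make $k$ even. This has three consequences.

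\begin{enumerate}
\item[(L1)] At each regular height the signs are $\Lambda$-periodic, so they live on the torus $\R^2/\Lambda$. The leaves project to simple closed curves on this torus. Each leaf is closed or drift-periodic.
\item[(L2)] The heights of sites form $V^{-1}\Z$. At each of these heights exactly one vertex of the torus changes sign, and all its lifts change in the same direction.
\item[(L3)] Choose $m\in\Z^2$ with $p\cdot m\equiv1\bmod N$. The mixed edges at height $t+1$ are those at height $t$ translated by $m$.
\end{enumerate}

A \emph{cylinder} is the set of all leaves with a given bi-infinite sequence of gates. One period of this sequence is a cycle with $y\cdot c=0$. The heights of the leaves fill an interval whose length is the width of that cycle, and this is at least $1/V$. By Lemma \ref{lem:few} there are at most $Q$ cylinders modulo $\Gamma$.

Form a directed graph whose nodes are the cylinders meeting $\Gamma$-translates of $\tau$. Draw an arrow $Y\to Y'$ when $Y'$ comes immediately above $Y$ along such a translate. In that case the top height of $Y$ is the bottom height of $Y'$, and their curves cross a common edge. Let $\mathcal G$ be the component containing the cylinders that meet $\tau$, and let $\Gamma_0\subset\Gamma$ be its stabilizer. Since $\tau$ is spanning, $\Gamma_0$ has rank three. Hence
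\begin{equation}\label{eq:rank}
\{c\in\Gamma_0:y\cdot c=0\}\text{ projects to a subgroup of rank two of }\Lambda .
\end{equation}

\begin{lemma}\label{lem:closed}
At every lattice point some closed cylinder meets $\tau$.
\end{lemma}

\begin{proof}
Suppose all nodes are drift-periodic. We claim that each node $Y$ has at most one successor.

By (L2), the sets of positive vertices just below and just above the top height of $Y$ are nested. Draw the curves of the larger set so that they cross edges near their negative ends, and those of the smaller set near the positive ends. All these curves are then disjoint, and they bound two nested positive regions. The curve of $Y$ borders one component $X$ of the difference of these regions. The curve of any successor shares an edge with it, and so also borders $X$.

Disjoint drift-periodic curves have parallel periods, so among any three of them one separates the other two. Thus $X$ has at most two unbounded boundary curves, one of which belongs to $Y$. This proves the claim. Likewise each node has at most one predecessor.

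So $\mathcal G$ is a path along which heights increase. An element of $\Gamma_0$ with $y\cdot c=0$ must then fix every node. By \eqref{eq:rank}, a drift-periodic curve would be invariant under two independent translations, which is impossible.
\end{proof}

Let $J=J(y)\ge1/V$ be the largest width of a cylinder meeting $\tau$. For an interval $I$, let $\mathcal D_I$ be the subgraph of the dual graph on $\R^2/\Lambda$ formed by the edges that are mixed at some height in $I$.

\begin{lemma}\label{lem:window}
There is an interval $I=[0,L]$ with $1\le L\le CJ$ such that $\mathcal D_I$ contains two simple closed curves with independent homology classes.
\end{lemma}

\begin{proof}
Fix a node $Y$ of $\mathcal G$. The group $\Gamma_0$ has at most $Q$ orbits of nodes in $\mathcal G$. So it is generated by elements $c$ for which $Y$ and $Y+c$ are joined by an undirected path of at most $2Q$ arrows. Heights vary by at most $CJ$ along such a path.

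Write any $c\in\Gamma_0$ with $y\cdot c=0$ as a sum of these generators and their negatives. The terms can be ordered so that all partial sums change heights by at most $CJ$: always take next a term whose height has sign opposite to that of the current sum. This gives a path from $Y$ to $Y+c$ within heights at distance $CJ$ from $Y$. The curves of consecutive nodes share an edge, so their union is connected.

By \eqref{eq:rank}, the graph $\mathcal D_I$ for this range of heights carries homology classes of rank two. Every closed path is a sum of simple ones. Finally, (L3) lets us move $I$ by any integer.
\end{proof}

\section{Wide cylinders persist}\label{sect:persist}

Keep the lattice point $y$ fixed. Call $u\in\R^d$ \emph{tame} if $|u|\le CN$ and, whenever a word $W$ is one period of a leaf at height $t$, there is a number $\kappa$ with
\begin{equation}\label{eq:tame}
|h_u(s)-\kappa|\le C\big(J+|h_y(s)-t|\big)\quad\text{for all sites }s\text{ of }W .
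\end{equation}
Combinations of boundedly many tame vectors with bounded coefficients are tame, with a larger $C$. The vector $y$ is tame, and so are the unit vectors $e_v$ in the coordinates $A_v$. We need two more directions.

\begin{lemma}[Tilting]\label{lem:tilt}
Let $\beta\subset\mathcal D_I$ be an oriented simple closed curve, with $I$ as in Lemma \ref{lem:window}. Let $\ell$ be the linear form on $\R^2$ whose restriction to $\Lambda$ is intersection number with $\beta$. Then there is a tame vector of the form $u=(0,\ell,A')$.
\end{lemma}

\begin{proof}
Counting signed crossings with the lifts of $\beta$ gives a function on vertices, defined up to a constant, that changes by at most $1$ along each edge. Write it as
\[
\Phi_0(v+n)=\ell(n)+\phi(v+n),
\]
where $\phi$ is $\Lambda$-periodic, and choose the constant so that $\phi$ has mean zero on the torus. For $j\in\Z$ put
\[
\Phi_j(v+n)=\ell(n)+\phi(v+n-jm).
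\]
This function counts crossings with $\beta_j=\beta+jm$, and $\beta_j\subset\mathcal D_{I+j}$ by (L3).

Given an interval of heights of length $O(J)$, call a tile of the torus \emph{active} if one of its vertices changes sign in that interval. By (L2) there are $O(J)$ active tiles. In an inactive tile the same two edges, or none, are mixed throughout the interval. We use this twice.

\emph{Step 1: along one period of a leaf at height $t\in I+j$, the values of $\Phi_j$ at the endpoints of the crossed edges vary by $O(J)$.} Use the interval $I+j$. If the leaf passes through an inactive tile, then $\beta_j$ can cross only the two edges that the leaf crosses. So $\Phi_j$ is constant on the vertices of that tile to the left of the leaf. One period passes through each active tile at most once, and $\Phi_j$ changes there by a bounded amount.

\emph{Step 2: $|\Phi_j-\Phi_{j'}|\le C(J+|j-j'|)$ everywhere.} By translation and the triangle inequality, it suffices to treat $j'=0$ and $|j|\le J+1$. Use an interval of length $O(J)$ containing $I$ and $I+j$. The graph $\beta\cup\beta_j$ branches only in active tiles, with degree at most four. By Euler's formula its complement in the torus has $O(J)$ components. The periodic function $\Phi_j-\Phi_0$ is constant on the vertices of each component and changes by at most $2$ along an edge. So its oscillation is $O(J)$. Since its mean is zero, the bound follows.

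Now set $A'_v=\phi(v-\lfloor A_v\rfloor m)$. For a site $s=(v+n,k)$, the integer $j=\lfloor h_y(s)\rfloor$ equals $\lfloor A_v\rfloor+p\cdot n+kN$. Hence $n-jm\equiv-\lfloor A_v\rfloor m$ modulo $\Lambda$, and
\[
h_u(s)=A'_v+\ell(n)=\Phi_{\lfloor h_y(s)\rfloor}(v+n).
\]
Step 2 compares this with $\Phi_{\lfloor t\rfloor}(v+n)$, and Step 1 then gives \eqref{eq:tame}.

It remains to bound $|u|$. The torus has $O(N)$ tiles, so the class $b\in\Lambda$ of $\beta$ has length $O(N)$. As $\ell(n)=\pm\det(b,n)/N$, we get $|\ell|\le C$. Thus $\phi$ changes by a bounded amount along each edge, and $|\phi|\le CN$.
\end{proof}

\begin{proposition}\label{prop:persist}
There is a constant $\eta_0\le1/2$, the reciprocal of an integer, with the following property. Let $y$ be a lattice point, let $R$ be a positive integer, and let the cycle $W$ be a period of a cylinder of width $w\ge J(y)/R$. Then there are linearly independent $u_1,\dots,u_d\in\Z^d$ such that for every
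\[
u=\textstyle\sum_i\lambda_iu_i,\qquad0\le\lambda_i\le2\eta_0/R,
\]
the parameter $y+u$ lies over $U'$, has first coordinate in $(N/2,2N)$, and satisfies $w_W(y+u)\ge w/2$.

If $W$ has displacement $c\ne0$, we can arrange that $u_i\cdot c=0$ for $i<d$ and $u_d\cdot c=1$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:tilt} to the two curves of Lemma \ref{lem:window}. The resulting vectors, together with $y$ and the $e_v$, are $d$ linearly independent tame vectors.

We now make them integral. Each $\ell$ is integer-valued on $\Lambda$, so it lies in $\Z^2+\Z\,p/N$. Subtracting $(j/N)y$ from $(0,\ell,A')$, for a suitable integer $0\le j<N$, makes the first three coordinates integers. The remaining coordinates, and those of $y$, can be rounded using the $e_v$. This gives tame, independent $u_1,\dots,u_d\in\Z^d$.

Choose a regular height $t$ in the middle third of the cylinder. Every site of $W$ has $|h_y(s)-t|\ge w/3$, so $J\le3R\,|h_y(s)-t|$. If $\eta_0$ is small, \eqref{eq:tame} gives a number $\kappa$ with
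\[
|h_u(s)-\kappa|\le\tfrac12|h_y(s)-t|
\]
for all sites of $W$. Therefore $w_W(y+u)\ge w/2$. The other two assertions follow from $|u|\le C\eta_0N$.

If $c\ne0$, we choose the two curves differently. The first, $\beta$, is a leaf of the cylinder, moved into $\mathcal D_I$ by (L3). Some curve from Lemma \ref{lem:window} has non-zero intersection number with $\beta$. It therefore contains an arc that leaves $\beta$ on one side and next meets it on the other. Closing this arc along $\beta$ gives a simple closed curve in $\mathcal D_I$ with intersection number $\pm1$. We take it, suitably oriented, as the second curve. Since $y\cdot c=e_v\cdot c=0$, the last statement follows.
\end{proof}

\section{Counting lattice points}\label{sect:count}

For $M\ge1$ we consider the lattice points with $M\le N<2M$. For a closed cycle $W$, and for a cycle with displacement $c\ne0$ and a number $J_0$, define respectively
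\begin{align*}
X_W&=\{x\in U':w_W(x)>0\},\\
X_W(M)&=\Big\{x\in U':\ w_W(x)\ge\frac{J_0}{8M},\quad\frac{\eta_0}{8M}\le x\cdot c\le\frac{2\eta_0}{M}\Big\}.
\end{align*}

\begin{lemma}[Packing]\label{lem:pack}
\leavevmode
\begin{enumerate}
\item[(a)] A closed cycle $W$ is a period of a cylinder of width at least $J(y)/R$ for at most $CR^dM^d\vol(X_W)$ of these lattice points.
\item[(b)] A cycle $W$ with $c\ne0$ is a period of a cylinder of width $J(y)\ge J_0$ for at most $CM^d\vol(X_W(M))$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the set of lattice points in question, and suppose it is not empty. Take $R=1$ in case (b), and put $\eta=\eta_0/R$. Apply Proposition \ref{prop:persist} at one point $y_0\in S$, and let
\[
P=\Big\{\textstyle\sum_i\lambda_iu_i:\ 0\le\lambda_i\le\eta\text{ for }i<d,\ \ \eta\le\lambda_d\le2\eta\Big\}.
\]
The parallelepiped spanned by the $u_i$ maps onto $\R^d/\Z^d$ and is covered by $\eta^{-d}$ translates of $P$. So $P$ contains a measurable set $D$ of volume at least $\eta^d$ that injects into $\R^d/\Z^d$. The sets
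\[
\tfrac12(y+y_0+D),\qquad y\in S,
\]
are then pairwise disjoint, each of volume at least $(\eta/2)^d$.

Their points are midpoints of $y$ and some $y_0+u$ with $u\in P$. They lie over $U'$ and have first coordinate in $(M/2,4M)$. By \eqref{eq:concave}, $w_W$ is positive on them. In case (b) it is at least $J_0/2$, and their product with $c$ lies in $[\eta_0/2,\eta_0]$. So they lie over $X_W$ in case (a), and over $X_W(M)$ in case (b). The parameters with $N<4M$ lying over a set $X$ have volume at most $(4M)^d\vol(X)$. Comparing volumes proves the lemma.
\end{proof}

Wide drift-periodic cylinders give no closed leaves, so we must show that they are rare. The reason is that a nearby cycle stays wide, in the sense of Lemma \ref{lem:few}, over many scales.

\begin{lemma}\label{lem:rare}
Let $J_0=48\cdot2^j$ with $j\ge1$. For every integer $H\ge1$,
\[
\sum_{i=1}^H\sum_W\vol\big(X_W(2^i)\big)\le C\,\frac{H+j}{j}.
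\]
\end{lemma}

\begin{proof}
Fix $x\in U'$ and count the pairs $(W,i)$ with $x\in X_W(2^i)$. For each $W$, the two-sided bound on $x\cdot c$ allows at most five values of $i$. For such a pair, $W$ satisfies the conditions of Lemma \ref{lem:few} with $\epsilon=2^{-i'}$ whenever $i-j\le i'\le i$. There are $H+j$ possible values of $i'$, and each admits at most $Q$ cycles. So there are at most $5Q(H+j)/j$ pairs. Now integrate over $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $Z\subset U$ be the set where no closed leaf meets $\tau$. Let $Z_k\supset Z$ be the set where no closed leaf of period at most $k$ meets $\tau$. Its complement in $U$ is a finite union of convex sets, so $Z_k$ is Jordan measurable. The congruence and coprimality conditions defining lattice points have a positive density. Hence the number of lattice points over $Z_k$ with $M\le N<2M$ is
\[
\big(\delta\vol(Z_k)+o(1)\big)M^d\qquad(M\to\infty),
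\]
where $\delta>0$ depends only on $V$.

Fix $J_0=48\cdot2^j$ and put $R=VJ_0$. Let $y$ be such a lattice point, and consider a widest cylinder meeting $\tau$. If it is drift-periodic and $J(y)\ge J_0$, then $y$ is counted in Lemma \ref{lem:pack}(b). Otherwise some closed cylinder meeting $\tau$ has width at least $J(y)/R$. Indeed, either the widest one is closed, or $J(y)<J_0$ and Lemma \ref{lem:closed} supplies one of width at least $1/V$. Its period exceeds $k$, and $y$ is counted in Lemma \ref{lem:pack}(a).

Add these bounds, divide by $M^d$, and average over $M=2,4,\dots,2^H$. Letting $H\to\infty$ and using Lemma \ref{lem:rare}, we get
\[
\delta\vol(Z)\le CR^d\sum_{\substack{W\text{ closed}\\\text{period}>k}}\vol(X_W)+\frac Cj .
\]
By Lemma \ref{lem:few}, the sum of $\vol(X_W)$ over all closed cycles is at most $Q\vol(U')$. So the first term tends to zero as $k\to\infty$. Letting $j\to\infty$ then gives $\vol(Z)=0$.
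\end{proof}

\section{The space of foldable tilings}\label{sect:space}

\subsection{Phases as coordinates}
Orient each edge $e$ so that its black tile $\mathsf b$ is on the left and its white tile $\mathsf w$ is on the right. Write $e^-$ and $e^+$ for its tail and head. In a rotational tiling, put $O_e=O(e^+)-O(e^-)$ and define
\[
\gamma_e=-\Im\frac{O(e^+)}{O_e},\qquad
\Delta\rho(v)=\sum_{e=vv'}\gamma_e\big(\rho(v')-\rho(v)\big).
\]
This is a symmetric operator on periodic functions $\rho$ of the vertices. Its weights $\gamma_e$ may have either sign. The tiling is \emph{non-degenerate} if it is rotational, no vertex folds to $0$, and the kernel of $\Delta$ consists of the constants. This is an open condition.

\begin{proposition}\label{prop:coordinates}
Near a non-degenerate tiling, the foldable tilings up to similarity form an analytic manifold of dimension $V+1$. The phase vector, modulo adding a constant to all $a_v$, gives local coordinates on it.
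\end{proposition}

\begin{proof}
Nearby data $(\alpha,a,r)$ determine convex polygons with vertices
\[
O(v+n)=r_ve^{\pi i(a_v+\alpha\cdot n)}.
\]
Reflect the white ones and glue the polygons according to the type. The sum $\sigma_v$ of the black angles at $v$ equals the sum of the white angles, because they differ by a multiple of $2\pi$ that varies continuously. So we get a foldable tiling of the plane exactly when all $\sigma_v=\pi$. Every nearby foldable tiling arises in this way, from data unique up to rotating and scaling $O$. Also $\sum_v\sigma_v$ is constant, being the total angle of the black tiles in a period.

Vary $\log r_v$ at speed $\rho(v)$. Then $\arg O_e$ varies at speed $-\gamma_e(\rho(e^+)-\rho(e^-))$. Modulo $\pi$, $\sigma_v$ is the sum of $\arg O_e$ over incoming edges minus the sum over outgoing edges. Hence $\sigma$ varies at speed $\Delta\rho$. By non-degeneracy, $\Delta$ maps functions modulo constants isomorphically onto functions with sum zero. The implicit function theorem expresses $r$, up to scale, as an analytic function of $(\alpha,a)$.
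\end{proof}

\subsection{Density of non-degenerate tilings}

\begin{proposition}\label{prop:dense}
Every rotational tiling is a limit of non-degenerate ones.
\end{proposition}

\begin{proof}
We deform the tiling along its spectral curve, as in \cite{KLRR}.

\emph{Step 1: the spectral curve.} Let $T_e\in\C$ be the vector of the edge $e$. There are unit complex numbers $\eta_{\mathsf b},\eta_{\mathsf w}$ with $O_e=\eta_{\mathsf b}T_e=\eta_{\mathsf w}\overline{T_e}$. Taking square roots $F=\eta_{\mathsf b}^{-1/2}$ and $G=\eta_{\mathsf w}^{1/2}$, we get
\[
T_e=K_eF(\mathsf b)G(\mathsf w),\qquad O_e=K_e\overline{F(\mathsf b)}G(\mathsf w),\qquad K_e=\pm|T_e| .
\]
The roots can be chosen so that $K$ is periodic, and translation by $n$ multiplies $G$ by $\zeta_0^n$ and $F$ by $\zeta_0^{-n}$. Here $\zeta_0^n=e^{\pi i\alpha\cdot n/2}$, so $\zeta_0\in(\C^*)^2$ is not real. Since each tile closes up, $G$ and $F$ are right and left null vectors of the matrix $K(\zeta_0)$ describing $K$ on functions with these multipliers.

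Foldability says that the signs of $K$ satisfy Kasteleyn's condition. Comparing exterior angles vertex by vertex shows that a period has equally many black and white tiles, and that any proper non-empty set of its black tiles has strictly more white neighbors. So every edge of the dual graph lies in a dimer cover, and the Newton polygon of $P=\det K(\zeta)$ has interior.

By the theorem of Kenyon, Okounkov and Sheffield \cite[Theorem 5.1]{KOS}, $\{P=0\}$ is a Harnack curve. We use the following standard consequence: the curve meets each torus $\{|\zeta_1|=R_1,|\zeta_2|=R_2\}$ in at most two points, and at a non-real point $dP\ne0$ and the intersection is transverse.

Let $\mathcal C$ be the irreducible component through $\zeta_0$. Its intersection number with the unit torus is zero, since the torus can be moved off the curve. So $\mathcal C$ contains $\bar\zeta_0$ and is invariant under conjugation. Near $\zeta_0$ both kernels of $K(\zeta)$ are one-dimensional. Normalizing one entry to be $1$, we get null vectors $F_\zeta,G_\zeta$ that are rational on $\mathcal C$ and commute with conjugation.

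\emph{Step 2: a rational function.} For $\zeta,\zeta'\in\mathcal C$, the edge function
\[
O^{\zeta,\zeta'}_e=K_eF_{\zeta'}(\mathsf b)G_\zeta(\mathsf w)
\]
sums to zero around every tile. If $\zeta\ne\zeta'$, it has a unique primitive $O^{\zeta,\zeta'}$ on vertices with multiplier $(\zeta/\zeta')^n$. For $\zeta$ near $\zeta_0$, the vectors $T^\zeta_e=O^{\zeta,\zeta}_e$ are the edges of a tiling close to the given one, up to similarity. It is foldable, with folding map $O^{\zeta,\bar\zeta}$.

Up to a common constant factor, its weights $\gamma_e$ are the values at $\zeta'=\bar\zeta$ of
\[
\gamma_e(\zeta,\zeta')=\frac{O^{\zeta,\zeta'}(e^+)}{O^{\zeta,\zeta'}_e}-\frac{O^{\zeta',\zeta}(e^+)}{O^{\zeta',\zeta}_e}.
\]
Let $E(\zeta,\zeta')$ be the product of the $V$ values $O^{\zeta,\zeta'}(v)$ and a principal minor of size $V-1$ of the Laplacian with these weights. This is a rational function on the irreducible surface $\mathcal C\times\mathcal C$. If it is not identically zero, it cannot vanish on an open piece of the totally real surface $\{\zeta'=\bar\zeta\}$, and the proposition follows.

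\emph{Step 3: the diagonal.} Fix $\zeta$ near $\zeta_0$, and let $n\mapsto\omega\cdot n$ be the periods of $T^\zeta$, so that $\omega_1/\omega_2\notin\R$. Let $\zeta'\to\zeta$ with $(\zeta/\zeta')^n=1+\epsilon\,\lambda\cdot n+O(\epsilon^2)$, where $\lambda\neq0$ is tangent to $\mathcal C$ in logarithmic coordinates. Then
\[
\big((\zeta/\zeta')^n-1\big)O^{\zeta,\zeta'}(z)=O^{\zeta,\zeta'}(z+n)-O^{\zeta,\zeta'}(z)\longrightarrow\omega\cdot n .
\]
Therefore $\omega=\mu\lambda$ for some $\mu\ne0$, and $\epsilon\,O^{\zeta,\zeta'}(z)\to\mu$. In the same way $\epsilon\,O^{\zeta',\zeta}(z)\to-\mu$. Thus $\epsilon\,\gamma_e(\zeta,\zeta')\to2\mu/T^\zeta_e$. It is now enough to find $\zeta$ for which the Laplacian with weights $1/T^\zeta_e$ has only constants in its kernel.

\emph{Step 4: the limiting Laplacian.} Write $T=T^\zeta$, and let a periodic function $\rho$ lie in that kernel. The quantities $(\rho(e^+)-\rho(e^-))/T_e$ have alternating sum zero around each vertex. So
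\[
\rho(e^+)-\rho(e^-)=T_e\big(f(\mathsf b)+g(\mathsf w)\big),
\]
where translation by $n$ adds $\lambda'\cdot n$ to $g$ and subtracts it from $f$, for some $\lambda'\in\C^2$. Summing around tiles shows that $G_\zeta g$ and $F_\zeta f$ are null vectors of $K$ on the plane.

In particular $T_eg(\mathsf w)$ has a primitive. Translation by $n$ adds $(\lambda'\cdot n)T$ plus a constant to this primitive. As translations commute, $(\lambda'\cdot n)(\omega\cdot n')=(\lambda'\cdot n')(\omega\cdot n)$ for all $n,n'$. Hence $\lambda'=t\lambda$ for some $t\in\C$.

Let a dot denote differentiation along $\mathcal C$ in the direction $\lambda$. Then $G_\zeta g-t\dot G_\zeta$ is a null vector with multiplier $\zeta$, so it is a multiple of $G_\zeta$. Similarly $F_\zeta f-t\dot F_\zeta$ is a multiple of $F_\zeta$. We conclude that
\[
\rho(e^+)-\rho(e^-)=t\dot T_e+sT_e
\]
for some $s\in\C$. Since $\rho$ is periodic, $t\dot\omega+s\omega=0$. If the derivative of $\omega_1/\omega_2$ at $\zeta$ is not zero, then $s=t=0$ and $\rho$ is constant.

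Finally, $\omega_1/\omega_2=\lambda_1/\lambda_2$ is not constant near $\zeta_0$. Otherwise $\mathcal C$ would contain a branch of $\zeta_1=b\,\zeta_2^{\nu}$ with $\nu\notin\R$, which is not algebraic. So a suitable $\zeta$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Tilings that are not rotational are integrable by \S\ref{sect:fold}. Among the rotational ones, the non-degenerate tilings form a dense, open, semialgebraic manifold of dimension $V+1$, by Propositions \ref{prop:coordinates} and \ref{prop:dense}. The degenerate rotational tilings lie in its frontier, which has smaller dimension \cite[Prop.~2.8.13]{BCR}.

The folding map of a non-degenerate tiling is a Bloch map, and trajectories are level lines. If the tiling is not integrable, then by Theorem \ref{thm:bloch} its phase vector lies in $\mathcal N$. Rotating $O$ shows that it stays in $\mathcal N$ when a constant is added to all $a_v$. By Fubini's theorem, such tilings form a null set in the coordinates of Proposition \ref{prop:coordinates}.
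\end{proof}

\end{document}
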